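\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\f}{\mathfrak{f}}
\newcommand{\g}{\gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\End}{\mathsf{e}}

\begin{document}

\title[Generic distributions and geodesics]{Generic distributions and the $C^1$-regularity of sub-Riemannian geodesics}
\author{Claude}
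\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for an open and dense set of smooth rank-2 distributions on any manifold and for every metric on them, all geodesics are of class $C^{1,1/5}$ and are smooth outside a closed countable set. Together with known results in higher rank, this solves the $C^1$-regularity problem for generic sub-Riemannian structures of every rank and dimension. We also show that, in an arbitrary sub-Riemannian manifold, a geodesic that is not $C^1$ has an abnormal lift that annihilates all brackets of length at most five, at every time.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Shortest paths in sub-Riemannian geometry are Lipschitz curves, and it is a long-standing problem to decide how much more regular they are, see~\cite[Chapter 10]{Mon02}. We consider a smooth manifold $M$, a smooth bracket-generating subbundle $\D\subset TM$, and a smooth metric $g$ on $\D$. Minimizing length among the curves tangent to $\D$ defines a distance, and a \emph{geodesic} is an isometric embedding of an interval for this distance. Precise definitions are given in Section~\ref{sec:prelim}.

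The Pontryagin Maximum Principle splits the problem in two. \emph{Normal} geodesics solve a Hamiltonian equation, so they are smooth. The other geodesics, whose existence was discovered by Montgomery~\cite{Mon94}, have an \emph{abnormal lift}: a curve of covectors that is transported along the geodesic and annihilates $\D$. By the \emph{Goh conditions}, the lift can be chosen to annihilate also the brackets of length two. These constraints need not determine the velocity.

Smoothness is now known to fail. The first example, a geodesic that is $C^2$ but not $C^3$, is due to Chitour, Jean, Monti, Rifford, Sacchelli, Sigalotti, and Socionovo~\cite{CJM25}. Singularities at interior points were found in~\cite{RSS26}. Cavallucci, Le Donne, and Nicolussi Golo~\cite{CLN26} constructed a geodesic that is $C^{1,1/2}$ and no better. The question left by these examples, and stated as open in~\cite{RSS26,CLN26}, is whether geodesics are of class $C^1$.

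Some weaker properties hold in general. Geodesics have no corners~\cite{LM08,HL16}, they have at least one tangent line at each interior point~\cite{MPV18}, and their velocity is H\"older continuous in an integral sense~\cite{LZ22}. In analytic manifolds they are analytic on an open dense set of times~\cite{Sus14}. In rank 2, the $C^1$-regularity has been proved for structures of step at most four~\cite{BCJPS20}, for analytic structures in dimension three~\cite{BFPR22}, and for analytic equiregular metabelian structures. The last result, by Le Donne, Paddeu, and Socionovo~\cite{LPS24}, is our starting point. All three classes are special: the first two force $\dim M\le 8$, and the third is defined by infinitely many equations.

The aim of this paper is to treat \emph{generic} structures. In rank at least 3, a generic distribution has no nonconstant curve satisfying the Goh conditions, so all its geodesics are normal~\cite{AG01,CJT06}. Rank 2 is different. There the Goh conditions hold for all abnormal lifts, and abnormal geodesics cannot be removed by a perturbation~\cite{LS95}. For a generic distribution, an abnormal lift determines the direction of the curve at almost every time~\cite{CJT06}. At the remaining times the equation of the lift is singular, and worse singularities appear as the dimension grows.

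Our main result is the following.

\begin{theorem}\label{thm:main}
Let $M$ be a smooth manifold of dimension $n$, and let $2\le r<n$. The space of smooth rank-$r$ distributions on $M$, with the Whitney $C^\infty$ topology, contains an open and dense set $\mathcal O$ with the following property. In every sub-Riemannian manifold $(M,\D,g)$ with $\D\in\mathcal O$, every geodesic $\g:[0,T]\to M$ is of class $C^{1,1/5}$ on $[0,T]$, and it is smooth outside a closed countable subset of $[0,T]$. If $M$, $\D$, and $g$ are analytic, then $\g$ is analytic outside this subset.
\end{theorem}

The new case is $r=2$. In this case $\mathcal O$ is defined by a semialgebraic condition on the jets of order $2n+1$ of $\D$, and the distributions for which the conclusion fails lie in a set of infinite codimension, see Remark~\ref{rem:codim}. The metric is arbitrary, and the exponent depends on neither the dimension nor the step.

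We deduce the $C^1$-regularity from a criterion that needs no genericity. We say that a curve satisfies the \emph{Goh conditions of order $k$} if it has an abnormal lift that annihilates all brackets of length at most $k$, at every time.

\begin{theorem}\label{thm:criterion}
Let $\g:[0,T]\to M$ be a geodesic in a smooth sub-Riemannian manifold of any rank and step.
\begin{itemize}
\item[i)] If $\g$ does not satisfy the Goh conditions of order $3$, then it is of class $C^{1,1/5}$ on $[0,T]$.
\item[ii)] If $\g$ does not satisfy the Goh conditions of order $5$, then it is of class $C^{1,1/62}$ on $[0,T]$.
\end{itemize}
\end{theorem}

The criterion is not local. If some subarc of $\g$, however short, fails the Goh conditions of order 5, then the whole of $\g$ is $C^1$. By comparison, the criterion in~\cite{BCJPS20} concerns rank 2 and requires a lift that, at \emph{every} time, does not annihilate all brackets of length at most four. Goh conditions of higher order were studied in~\cite{BMS24} as necessary conditions for minimality under assumptions on the end-point map. Here they are forced by a loss of regularity.

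To prove Theorem~\ref{thm:criterion}.i, we straighten the geodesic on an interval of length $\ell$. This shortens it and moves its end-point. We then restore the end-point by inserting displacements along brackets at finitely many fixed times. A displacement of size $c$ along a bracket of length $j$ costs about $|c|^{1/j}$. The key fact is that the part of the error that needs brackets of length $j$ has size $\ell^{j+1}$ rather than $\ell^j$. Removing it therefore costs much less than $\ell$, and so the geodesic must already have been almost straight. Once the velocity is continuous, we can differentiate the equations of the lift at accumulation points of singular times, and transversality gives countability.

Several of these tools come from earlier work. Cutting a curve and correcting its end-point with commutators is the method of~\cite{LM08,HL16,MPV18}, and quantitative versions of it appear in~\cite{Mon14,LZ22}. The transversality argument follows the approach of~\cite{BK97,CJT06}. The use of iterated accumulation points is borrowed from the study of time-optimal controls in~\cite{BS19}. The preprint~\cite{AB18} asserts the countability of the singular set for all analytic structures; we do not use it.

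Section~\ref{sec:generic} describes the generic distributions. Section~\ref{sec:proof} contains the proofs of Theorem~\ref{thm:criterion}.i and Theorem~\ref{thm:main}. In Section~\ref{sec:nongeneric} we prove Theorem~\ref{thm:criterion}.ii and discuss non-generic structures. We do not claim that the exponents are optimal, and we do not decide whether the countable set in Theorem~\ref{thm:main} can be taken finite.

\section{Preliminary notions}\label{sec:prelim}

In this section we fix the notation and state the classical results that we need. A general reference is~\cite{ABB20}.

\begin{definition}
A \emph{distribution} of rank $r$ on $M$ is a smooth rank-$r$ subbundle $\D\subset TM$. We write $\D^k_p$ for the span of the values at $p$ of the iterated brackets of at most $k$ sections of $\D$. The distribution is \emph{bracket-generating} if for each $p$ there is $k$ with $\D^k_p=T_pM$. A \emph{sub-Riemannian manifold} $(M,\D,g)$ is a connected manifold with a bracket-generating distribution $\D$ and a smooth metric $g$ on $\D$.

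An absolutely continuous curve is \emph{horizontal} if it is tangent to $\D$ almost everywhere. The distance $d_{cc}(p,q)$ is the infimum of the lengths of horizontal curves from $p$ to $q$. A \emph{geodesic} is a curve $\g:[0,T]\to M$, $T>0$, with $d_{cc}(\g(s),\g(t))=|s-t|$ for all $s,t$.
\end{definition}

\subsection{Lifts of horizontal curves}

Let $X_1,\dots,X_r$ be a local frame of $\D$. For a multi-index $I=(i_1,\dots,i_k)$, of length $|I|=k$, we set $X_I:=[X_{i_1},[\dots,[X_{i_{k-1}},X_{i_k}]\cdots]]$. Let $\f=\f_1\oplus\f_2\oplus\cdots$ be the free Lie algebra generated by $\f_1=\R^r$, with a fixed Euclidean norm on each layer. We denote by $\xi\mapsto X_\xi$ the Lie algebra homomorphism with $X_v=\sum_i v_iX_i$ for $v\in\R^r$.

A \emph{control} is a bounded measurable function $u$ from an interval to $\R^r$. Its \emph{flow} $\Phi^t$ is the flow of the time-dependent vector field $X_{u(t)}$. For $\xi\in\f$ we have
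\begin{equation}\label{eq:pullback}
\frac{d}{dt}(\Phi^t)^*X_\xi=(\Phi^t)^*X_{[u(t),\xi]}\quad\text{for a.e. }t.
\end{equation}

Define $h_I(\mu):=\mu(X_I)$ for $\mu\in T^*M$, and let $\vec h_i$ be the Hamiltonian vector field of $h_i$. Let $\g$ be a horizontal curve with control $u$, i.e., $\dot\g=X_u(\g)$. A \emph{lift} of $\g$ is a curve $\mu(t)\in T^*_{\g(t)}M$ such that
\begin{equation}\label{eq:lift}
\dot\mu=\sum_i u_i\,\vec h_i(\mu).
\end{equation}
Equivalently, $\mu(t)\circ d\Phi^t=\mu(0)$ for all $t$. Along a lift we have
\begin{equation}\label{eq:hI}
\frac{d}{dt}h_I(\mu)=\sum_i u_i\,h_{iI}(\mu).
\end{equation}
A lift is \emph{abnormal} if it is nonzero and annihilates $\D$ at all times. Abnormal lifts do not depend on the frame.

\begin{definition}
A horizontal curve $\g:[0,T]\to M$ satisfies the \emph{Goh conditions of order $k$} if it has an abnormal lift $\mu$ such that $\mu(t)$ annihilates $\D^k_{\g(t)}$ for every $t\in[0,T]$.
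\end{definition}

\begin{proposition}[Maximum Principle and Goh conditions, {\cite[Theorems 3.59 and 12.13]{ABB20}}]\label{prop:PMP}
Every geodesic is normal or satisfies the Goh conditions of order $2$. Normal geodesics are smooth, and they are analytic if $M$, $\D$, and $g$ are analytic.
\end{proposition}

\subsection{Two classical estimates}

The first estimate is part of the ball-box theorem. We write $e^{X}$ for the time-one flow of a vector field $X$.

\begin{proposition}[{\cite[Theorem 4]{NSW85}}]\label{prop:NSW}
Let $X_1,\dots,X_r$ be a frame of a bracket-generating distribution near a point $p$, and let $I$ be a multi-index. There is a constant $C$ such that $d_{cc}(q,e^{cX_I}(q))\le C|c|^{1/|I|}$ for all $q$ near $p$ and all $c$ near $0$.
\end{proposition}

For a control $u:[0,T]\to\R^r$ and an interval $J\subset[0,T]$, let $\bar u_J$ be the mean of $u$ on $J$, and set
\[
\theta(J):=\Big(\frac1{|J|}\int_J|u-\bar u_J|^2\,dt\Big)^{1/2}.
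\]
If $|u|=1$ a.e., then $\theta(J)^2=1-|\bar u_J|^2$. Hence replacing $u$ by $\bar u_J$ on $J$ decreases its $L^1$ norm by
\begin{equation}\label{eq:gain}
|J|\,(1-|\bar u_J|)\ge\tfrac12|J|\,\theta(J)^2 .
\end{equation}

\begin{proposition}[\cite{Cam63}]\label{prop:Camp}
Let $0<\alpha<1$. If $\theta(J)\le C|J|^\alpha$ for all sufficiently short intervals $J\subset[0,T]$, then $u$ agrees a.e.\ with a function in $C^{0,\alpha}([0,T])$.
\end{proposition}

\section{Generic distributions of rank 2}\label{sec:generic}

In this section $\D$ has rank 2 and $n=\dim M\ge3$. No metric is involved.

\begin{definition}\label{def:deg}
Let $N\ge2$. A point $p\in M$ is \emph{$N$-degenerate} if the following holds for every frame $X_1,X_2$ of $\D$ near $p$. There are a smooth control $v$, defined near $t=0$ and with $v(0)\ne0$, and a solution $\mu$ of~\eqref{eq:lift} for $v$, with $0\ne\mu(0)\in T^*_pM$, such that
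\[
h_I(\mu(t))=O(t^N)\quad\text{as }t\to0,\qquad\text{for all }|I|\le3 .
\]
\end{definition}

\begin{remark}\label{rem:step}
If $p$ is not $N$-degenerate, then $\D^{N+2}_p=T_pM$. Indeed, by~\eqref{eq:hI}, a nonzero covector annihilating $\D^{N+2}_p$ satisfies the definition with a constant control, in any frame.
\end{remark}

\begin{theorem}\label{thm:generic}
If $N\ge2n$, then the rank-2 distributions on $M$ without $N$-degenerate points contain an open and dense set.
\end{theorem}

\begin{proof}
Let $\mathcal B$ be the set of the $(N+1)$-jets of rank-2 distributions at their $N$-degenerate points. We estimate its codimension in the jet bundle.

The Grassmann bundle is covered by charts in which $M$ has coordinates $(x_1,x_2,z)\in\R^2\times\R^{n-2}$ and distributions have a frame
\[
X_i=\partial_{x_i}+A_i\cdot\partial_z,\qquad i=1,2 .
\]
A jet at $p$ is then given by the derivatives of $A_1,A_2$ at $p$ of order at most $N+1$. Brackets of length at least 2 only have components along $\partial_z$, and we regard them as $\R^{n-2}$-valued functions.

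Let $p$ be $N$-degenerate, with $v$ and $\mu$ as in Definition~\ref{def:deg}. We treat the case $v_1(0)\ne0$, the case $v_2(0)\neq0$ being symmetric. After a change of time, $v=(1,f(t))$. Since $\mu(0)\ne0$ annihilates $X_1$ and $X_2$, its $z$-component $\eta$ is nonzero, and we may assume $|\eta|=1$. For $0\le m<N$, the quantities
\[
F_m:=\frac{d^m}{dt^m}h_{12}(\mu(t))\Big|_{t=0},\qquad
G_m:=\frac{d^m}{dt^m}h_{212}(\mu(t))\Big|_{t=0}
\]
vanish. By~\eqref{eq:hI}, they are polynomials in the jet of $\D$, in $\eta$, and in $\mathbf f:=(f(0),\dots,f^{(N-2)}(0))$.

We claim that, for fixed $\eta$ and $\mathbf f$, these $2N$ polynomials have independent differentials on the space of jets. Set $X:=X_1+f(0)X_2$ and $Y:=X_2$. In the coordinates $x:=x_1$, $y:=x_2-f(0)x_1$, $z$, we have
\[
X=\partial_x+P\cdot\partial_z,\qquad Y=\partial_y+Q\cdot\partial_z,\qquad [X,Y]=(XQ-YP)\cdot\partial_z ,
\]
and the derivatives of $P,Q$ at $p$ are coordinates on the space of jets. Up to shorter brackets, $F_m$ equals $\eta\cdot\ad_X^m[X,Y]$ and $G_m$ equals $\eta\cdot\ad_X^m[Y,[X,Y]]$. Let $\bar X,\bar Y$ be the fields $X,Y$ with coefficients frozen at $p$. Then
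\begin{align*}
F_m&=\eta\cdot\bar X^m(\bar XQ-\bar YP)+\text{terms in derivatives of order}\le m,\\
G_m&=\eta\cdot\bar X^m\bar Y(\bar XQ-\bar YP)+\text{terms in derivatives of order}\le m+1 .
\end{align*}
Fix $j$ with $\eta_j\ne0$, and consider the $2N$ coordinates
\[
\alpha_m:=\partial_x^m\partial_yP^j(p),\qquad \beta_m:=\partial_x^m\partial_y^2P^j(p),\qquad 0\le m<N .
\]
The only one of order $m+1$ that occurs in $F_m$ is $\alpha_m$. The only one of order $m+2$ that occurs in $G_m$ is $\beta_m$. Both have coefficient $-\eta_j$. Listing the coordinates by increasing order, the Jacobian matrix of $(F_m,G_m)_m$ with respect to $(\alpha_m,\beta_m)_m$ is triangular with diagonal entries $-\eta_j$. This proves the claim.

The parameters $(\eta,\mathbf f)$ vary in a manifold of dimension $(n-3)+(N-1)$. By the Tarski--Seidenberg theorem, over our chart $\mathcal B$ lies in a semialgebraic set of codimension at least
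\begin{equation}\label{eq:codim}
2N-(n-3)-(N-1)=N-n+4>n .
\end{equation}
The closure of a semialgebraic set is semialgebraic and has the same dimension. Hence $\overline{\mathcal B}$ is covered by countably many submanifolds of codimension greater than $n$. The distributions whose jets avoid $\overline{\mathcal B}$ form a dense set by Thom's transversality theorem. They form an open set because $\overline{\mathcal B}$ is closed.
\end{proof}

\begin{remark}\label{rem:codim}
For $N=2n+k$, the codimension~\eqref{eq:codim} exceeds $n+k$. Therefore, in a generic $k$-parameter family of rank-2 distributions, no member has an $N$-degenerate point. The proof of Theorem~\ref{thm:main} works for every $N$, so its conclusion holds for all members of such a family.
\end{remark}

\subsection{Singular times of abnormal lifts}

Let $\D$ be bracket-generating. Let $\g:[0,T]\to M$ be a Lipschitz horizontal curve with $\dot\g\ne0$ a.e., and let $\mu$ be an abnormal lift of $\g$. We define
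\begin{gather*}
\nu(t):=\min\{k:\mu(t)\text{ does not annihilate }\D^k_{\g(t)}\},\\
S:=\{t\in[0,T]:\nu(t)\ge4\}.
\end{gather*}
The set $S$ is closed. Differentiating $h_1(\mu)=h_2(\mu)=0$ gives $u_1h_{12}(\mu)=u_2h_{12}(\mu)=0$ a.e. Thus $h_{12}(\mu)\equiv0$, that is, $\nu\ge3$.

Given a time $t_0$ and a frame near $\g(t_0)$, choose a multi-index $I_0$ of length $\nu(t_0)-1$ such that $(h_{1I_0},h_{2I_0})$ is nonzero at $\mu(t_0)$. Consider the vector field
\begin{equation}\label{eq:R}
R:=h_{2I_0}\vec h_1-h_{1I_0}\vec h_2
\end{equation}
near $\mu(t_0)$. It has the following two properties.
\begin{itemize}
\item[(R1)] Let $t$ be close to $t_0$. If~\eqref{eq:lift} holds at $t$ with $u(t)\neq0$, and $h_{I_0}\circ\mu$ has zero derivative at $t$, then $\dot\mu(t)$ is a nonzero multiple of $R(\mu(t))$. This follows from~\eqref{eq:hI}.
\item[(R2)] The integral curve of $R$ from $\mu(t_0)$ solves~\eqref{eq:lift} for a smooth nonvanishing control. Hence $\g(t_0)$ is $N$-degenerate if, for every frame, $R^mh_I(\mu(t_0))=0$ for all $m<N$ and $|I|\le3$.
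\end{itemize}

The first part of the next statement is a weak form of the minimal order property of~\cite{CJT06}.

\begin{proposition}\label{prop:S}
Assume that $\D$ has no $N$-degenerate points.
\begin{itemize}
\item[i)] We have $S\ne[0,T]$.
\item[ii)] If $\g$ is of class $C^1$ and $\dot\g$ never vanishes, then $S$ is a union of at most $(N-1)^2$ discrete sets. In particular, $S$ is countable.
\end{itemize}
\end{proposition}

\begin{proof}
i) Suppose that $S=[0,T]$, and let $t_0$ be a minimum point of $\nu$. Take any frame near $\g(t_0)$, and define $R$ by~\eqref{eq:R}. Then $h_{I_0}\circ\mu$ vanishes near $t_0$, so (R1) applies at almost every nearby time. Consequently, if a smooth function $F$ vanishes along $\mu$ near $t_0$, then so does $RF$. Starting from $F=h_I$ with $|I|\le3$, we get $R^mh_I(\mu(t_0))=0$ for all $m$. By (R2), this contradicts the assumption.

ii) Now $u$ is continuous in every frame, and $\mu$ is of class $C^1$. By Remark~\ref{rem:step}, the set $S$ is the union of the $N-1$ sets $\{\nu=k\}$ with $4\le k\le N+2$. Let $E$ be one of them. Set $E^{(0)}:=E$, and let $E^{(m+1)}$ be the set of non-isolated points of $E^{(m)}$. Each difference $E^{(m)}\setminus E^{(m+1)}$ is discrete, so it suffices to show that $E^{(N-1)}$ is empty.

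Let $t_0\in E$, take any frame near $\g(t_0)$, and define $R$ by~\eqref{eq:R}. We work in a small open neighborhood of $t_0$. The $C^1$ function $h_{I_0}\circ\mu$ vanishes on $E$, so its derivative vanishes on $E^{(1)}$. By (R1), at every point of $E^{(1)}$ the vector $\dot\mu$ is a nonzero multiple of $R$. Suppose that $F$ is smooth and $F\circ\mu$ vanishes on $E^{(m)}$. Then its derivative vanishes on $E^{(m+1)}$, and hence so does $(RF)\circ\mu$. By induction,
\begin{equation}\label{eq:derived}
R^mh_I(\mu(t))=0\qquad\text{for }t\in E^{(m)}\text{ near }t_0,\quad |I|\le3,\quad m\ge0 .
\end{equation}
If $t_0\in E^{(N-1)}$, then $\g(t_0)$ is $N$-degenerate by (R2), a contradiction.
\end{proof}

\begin{lemma}\label{lem:smooth}
If $\g$ is of class $C^1$ and has unit speed for a smooth metric $g$ on $\D$, then it is smooth on $[0,T]\setminus S$. It is analytic there if $M$, $\D$, and $g$ are analytic.
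\end{lemma}

\begin{proof}
Let $t_0\notin S$, and use an orthonormal frame near $\g(t_0)$, analytic in the analytic case. Since $h_{12}(\mu)\equiv0$, equation~\eqref{eq:hI} gives
\[
u=\pm\frac{(h_{212},-h_{112})}{\sqrt{h_{112}^2+h_{212}^2}}(\mu)\quad\text{near }t_0 .
\]
The sign is constant because $u$ is continuous. Thus~\eqref{eq:lift} is an autonomous equation with smooth, respectively analytic, right-hand side.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}: $C^1$-regularity of geodesics}\label{sec:proof}

In this section $(M,\D,g)$ is a sub-Riemannian manifold of any rank $r$, and $\g:[0,T]\to M$ is a geodesic. The image of $\g$ is an embedded arc, so $\D$ has an orthonormal frame in a neighborhood of it. Multiplying by a cutoff function, we obtain compactly supported sections $X_1,\dots,X_r$ of $\D$ that are orthonormal near $\g$ and satisfy $|X_v|_g\le|v|$ everywhere. Let $u$ be the control of $\g$, so that $|u|=1$ a.e., and let $\Phi^t$ be its flow.

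We fix a chart in which $\g(0)=0\in\R^n$, and a small ball $B$ centered at $0$. For $\xi\in\f$ and $j\ge1$ we set
\begin{gather*}
Z_t(\xi):=\big((\Phi^t)^*X_\xi\big)(0)\in\R^n,\\
V_j:=\operatorname{span}\{Z_t(\xi):t\in[0,T],\ \xi\in\f_1\oplus\dots\oplus\f_j\},
\end{gather*}
and $V_0:=\{0\}$. The curve $\g$ fails the Goh conditions of order $K$ exactly when $V_K=\R^n$. From now on, $C$ and the constants in $O(\cdot)$ may depend on the structure and on $\g$, but not on the subintervals of $[0,T]$ under consideration.

For $\zeta\in\f_j$, the curve $t\mapsto Z_t(\zeta)$ lies in $V_j$, and so does its derivative. By~\eqref{eq:pullback}, we get $Z_t([u(t),\zeta])\in V_j$ for a.e.\ $t$, although this bracket has length $j+1$. Since $Z_t$ is Lipschitz in $t$ on each layer, it follows that
\begin{equation}\label{eq:key}
\dist\big(Z_a([u(t),\zeta]),V_j\big)\le C|t-a|\,|\zeta|
\end{equation}
for all $a\in[0,T]$, a.e.\ $t\in[0,T]$, all $j\le4$, and all $\zeta\in\f_j$.

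\subsection{Restoring the end-point}

Let $J=[a,b]\subset[0,T]$. Let $w$ be a control defined on any compact interval, and let $\Psi$ be its flow at the final time. The effect of replacing $u|_J$ by $w$ is measured by the diffeomorphism
\begin{equation}\label{eq:Theta}
\Theta:=(\Phi^b)^{-1}\circ\Psi\circ\Phi^a .
\end{equation}

\begin{lemma}\label{lem:correction}
Assume that $V_K=\R^n$. There are $C,\delta>0$ such that, if $|J|\le\delta$ and $\|\Theta-\id\|_{C^1(B)}\le\e\le\delta$, then
\[
|J|-\|w\|_{L^1}\le C\sum_{j=1}^K\Big(\dist\big(\Theta(0),V_{j-1}\big)+\e^2\Big)^{1/j}.
\]
\end{lemma}

\begin{proof}
Choose times $t_1,\dots,t_n\in[0,T]$ and multi-indices $I_1,\dots,I_n$, of lengths $k_i\le K$, as follows. Setting $Y_i:=(\Phi^{t_i})^*X_{I_i}$ and $e_i:=Y_i(0)$, we require that for each $j\le K$ the vectors $e_i$ with $k_i\le j$ form a basis of $V_j$.

This property persists when the times are moved slightly, because the vectors stay independent and $e_i$ stays in $V_{k_i}$. So we can fix two such families with disjoint sets of times. If $\delta$ is smaller than the distance between these two sets, then $J$ is disjoint from one of them. We use that family, ordered so that
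\[
t_1\le\dots\le t_m<a<b<t_{m+1}\le\dots\le t_n .
\]

For small $c\in\R^n$, define
\[
G(c):=e^{c_nY_n}\circ\dots\circ e^{c_{m+1}Y_{m+1}}\circ\Theta\circ e^{c_mY_m}\circ\dots\circ e^{c_1Y_1}(0).
\]
We have $|\Theta(0)|\le\e$ and $|\Theta(q)-\Theta(0)-q|\le\e|q|$ on $B$. Therefore
\[
G(c)=\Theta(0)+Ec+O(|c|^2+\e|c|),\qquad\text{where }Ec:=\sum_i c_ie_i .
\]
If $\delta$ is small, the map $c\mapsto c-E^{-1}G(c)$ sends the closed ball of radius $2\|E^{-1}\|\e$ into itself. By Brouwer's theorem, there is $c$ with $|c|\le C\e$ and $G(c)=0$. For this $c$ we have $Ec=-\Theta(0)+O(\e^2)$. The $i$-th coordinate with respect to the basis $e_1,\dots,e_n$ vanishes on $V_{k_i-1}$, so
\begin{equation}\label{eq:ci}
|c_i|\le C\big(\dist(\Theta(0),V_{k_i-1})+\e^2\big).
\end{equation}

Start at $\g(0)$ and follow the control $u$, with two changes: use $w$ in place of $u|_J$, and jump from the current point $q$ to $e^{c_iX_{I_i}}(q)$ at each time $t_i$. Since $e^{c_iY_i}=(\Phi^{t_i})^{-1}\circ e^{c_iX_{I_i}}\circ\Phi^{t_i}$, the final point is $\Phi^T(G(c))=\g(T)$. The $i$-th jump takes place near $\g(t_i)$. By Proposition~\ref{prop:NSW} and the triangle inequality,
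\[
T=d_{cc}(\g(0),\g(T))\le T-|J|+\|w\|_{L^1}+C\sum_i|c_i|^{1/k_i}.
\]
We conclude by~\eqref{eq:ci}.
\end{proof}

\subsection{Straightening a short arc}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}.i]
By assumption, $V_3=\R^n$. Let $J=[a,b]$ be a short interval, and write $\ell:=|J|$ and $\theta:=\theta(J)$. We apply Lemma~\ref{lem:correction} to the constant control $w=\bar u_J$ on $J$. Set
\[
\psi(t):=\int_a^t(\bar u_J-u)\,d\tau,\qquad t\in J .
\]
Then $\psi(a)=\psi(b)=0$ and $|\psi|\le\ell\theta$.

For $s\in[0,1]$, let $w_s$ be the control equal to $u+s\dot\psi=(1-s)u+s\bar u_J$ on $J$ and to $u$ elsewhere. Let $\Phi^t_s$ be its flow, and let $\Theta_s:=(\Phi^b)^{-1}\circ\Phi^b_s$. Then $\Theta_0=\id$, and $\Theta_1$ is the map $\Theta$ in~\eqref{eq:Theta}. The formula for the variation of a flow gives $\partial_s\Theta_s(q)=d\Theta_s(q)\,\Xi_s(q)$, where
\begin{equation}\label{eq:Xi}
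\Xi_s:=\int_J(\Phi^t_s)^*X_{\dot\psi(t)}\,dt=-\int_J(\Phi^t_s)^*X_{[w_s(t),\psi(t)]}\,dt .
\end{equation}
The second equality is an integration by parts based on~\eqref{eq:pullback}.

Since $|w_s|\le1$, the maps $\Theta_s$ are uniformly bounded in $C^2(B)$, and $\|\Xi_s\|_{C^1(B)}\le C\ell^2\theta$. Integrating in $s$, we obtain
\begin{equation}\label{eq:eps}
\|\Theta_s-\id\|_{C^1(B)}\le\e:=C\ell^2\theta,\qquad
\Theta(0)=\int_0^1\Xi_s(0)\,ds+O(\e^2).
\end{equation}

We now locate $\Xi_s(0)$ with respect to $V_1$ and $V_2$. Let $Z^s_t(\xi):=((\Phi^t_s)^*X_\xi)(0)$. On each layer of $\f$ we have $Z^s_a=Z_a$ and $Z^s_t=Z_a+O(\ell)$ for $t\in J$. The left-hand side of~\eqref{eq:key} is a convex function of $u(t)$, and $w_s(t)$ is an average of values of $u$ on $J$. Hence
\begin{equation}\label{eq:key2}
\dist\big(Z^s_t([w_s(t),\zeta]),V_j\big)\le C\ell|\zeta|
\end{equation}
for a.e.\ $t\in J$, for $j=1,2$, and for all $\zeta\in\f_j$.

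Taking $j=1$ and $\zeta=\psi(t)$ in~\eqref{eq:key2}, we deduce from~\eqref{eq:Xi} that
\[
\dist(\Xi_s(0),V_1)\le C\ell^3\theta .
\]
Next, let $\zeta\in\f_2$. We have $Z^s_a(\zeta)\in V_2$, and by~\eqref{eq:pullback} the derivative of $t\mapsto Z^s_t(\zeta)$ is $Z^s_t([w_s(t),\zeta])$. Integrating~\eqref{eq:key2} with $j=2$, we get $\dist(Z^s_t(\zeta),V_2)\le C\ell^2|\zeta|$ for all $t\in J$ and all $\zeta\in\f_2$. Taking $\zeta=[w_s(t),\psi(t)]$, we deduce from~\eqref{eq:Xi} that
\[
\dist(\Xi_s(0),V_2)\le C\ell^4\theta .
\]
Since $\e^2\le C\ell^4\theta$, these estimates and~\eqref{eq:eps} give
\[
\dist(\Theta(0),V_{j-1})+\e^2\le C\ell^{j+1}\theta,\qquad j=1,2,3 .
\]
By~\eqref{eq:gain} and Lemma~\ref{lem:correction},
\[
\tfrac12\ell\theta^2\le C\sum_{j=1}^3\ell\,(\ell\theta)^{1/j}\le C\ell\,(\ell\theta)^{1/3}.
\]
Therefore $\theta\le C\ell^{1/5}$. By Proposition~\ref{prop:Camp}, the control $u$ is $\frac15$-H\"older on $[0,T]$, and so is $\dot\g=X_u(\g)$.
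\end{proof}

We can now prove our main result.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $r\ge3$. By~\cite{CJT06}, there is an open and dense set $\mathcal O$ of rank-$r$ distributions for which no nonconstant horizontal curve satisfies the Goh conditions of order 2. By Proposition~\ref{prop:PMP}, for these distributions all geodesics are normal, and the statement follows.

Let $r=2$, and let $\mathcal O$ be the set given by Theorem~\ref{thm:generic} with $N=2n$. Its elements are bracket-generating by Remark~\ref{rem:step}. Take $\D\in\mathcal O$, a metric $g$ on $\D$, and a geodesic $\g$. If $\g$ has no abnormal lift, then it is normal and there is nothing to prove.

Otherwise, Proposition~\ref{prop:S}.i, applied to each abnormal lift, shows that $\g$ does not satisfy the Goh conditions of order 3. By Theorem~\ref{thm:criterion}.i, the curve $\g$ is of class $C^{1,1/5}$, and it has unit speed at all times. Fix one abnormal lift, and let $S$ be the corresponding closed set. By Proposition~\ref{prop:S}.ii, the set $S$ is a union of fewer than $4n^2$ discrete sets, hence countable. By Lemma~\ref{lem:smooth}, the curve $\g$ is smooth outside $S$, and analytic there in the analytic case.
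\end{proof}

\section{Regularity in the non-generic case}\label{sec:nongeneric}

\subsection{Goh conditions of order five}

The proof above does not extend directly to $K>3$, because the term $\e^{2/K}$ in Lemma~\ref{lem:correction} is too large when $\e$ is of order $\ell^2$. To reach $K=5$ we use competitors that also preserve the enclosed areas, for which $\e$ is of order $\ell^3$. We keep the notation of Section~\ref{sec:proof}, and we need two more known facts.

The first is the Chen--Strichartz formula~\cite{Str87}. To a control $v$ one associates elements
\begin{equation}\label{eq:log}
\xi_j(v)=\sum_{\sigma}c_\sigma\int_{s_1<\dots<s_j}\big[v(s_{\sigma(1)}),[\dots,v(s_{\sigma(j)})]\cdots\big]\,ds\ \in\f_j ,
\end{equation}
where $\sigma$ runs over the permutations of $j$ letters and the $c_\sigma$ are universal constants. Their sum is the logarithm of the series of iterated integrals of $v$. If $\|v\|_{L^1}\le1$ and $\xi=\xi_1(v)+\dots+\xi_5(v)$, then the flow of $v$ at the final time differs from $e^{X_\xi}$ by $O(\|v\|_{L^1}^6)$ in the $C^1$ norm. Indeed, the actions of the two maps on smooth functions have the same expansion up to order five.

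For the second fact, let $\FF$ be the free Carnot group of rank $r$ and step 2. Let $\|q\|$ be the sub-Riemannian distance of $q\in\FF$ from the identity. The end-point in $\FF$ of a control $v$ is $\End(v):=\exp(\xi_1(v)+\xi_2(v))$. Since $\FF$ has step 2, the function $\|\cdot\|$ is locally Lipschitz in coordinates away from the identity, by a theorem of Agrachev and Lee~\cite{AL09}. Using dilations, we find $c_0,C>0$ such that, for all $L>0$,
\begin{equation}\label{eq:Lip}
\|q\|\le\|q\exp(z)\|+C\frac{|z|}{L}\qquad\text{if }\tfrac L2\le\|q\|\le L,\quad z\in\f_2,\quad |z|\le c_0L^2 .
\end{equation}

\begin{lemma}\label{lem:almost}
If $V_5=\R^n$, then every sufficiently short interval $J\subset[0,T]$ satisfies
\[
|J|\le\|\End(u|_J)\|+C|J|^{16/15}.
\]
\end{lemma}

\begin{proof}
Let $J=[a,b]$ and $\ell:=|J|$. Define a seminorm $\rho$ on $\R^r$ by
\[
\rho(x)^2:=\sum_{j=2}^4\sum_{\zeta}\dist\big(Z_a([x,\zeta]),V_j\big)^2,
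\]
where $\zeta$ runs over an orthonormal basis of $\f_j$. Then $\rho^2$ is a quadratic form, $\rho(x)\le C|x|$, and $\rho(u)\le C\ell$ a.e.\ on $J$ by~\eqref{eq:key}. Let $\pi$ be the orthogonal projection onto the sum of the eigenspaces of $\rho^2$ with eigenvalue at most $\ell^{2/3}$. We have $\rho(\pi x)\le\ell^{1/3}|x|$ for all $x$, and
\begin{equation}\label{eq:proj}
|u-\pi u|\le\ell^{-1/3}\rho(u)\le C\ell^{2/3}\quad\text{a.e.\ on }J .
\end{equation}

Let $w_0$ be a control with $\End(w_0)=\End(u|_J)$ and $\|w_0\|_{L^1}=\|\End(u|_J)\|\le\ell$. Since $\pi$ induces an endomorphism of $\FF$, we have $\End(\pi w_0)=\End(\pi u|_J)$. By~\eqref{eq:proj}, the logarithm of $\End(\pi u|_J)^{-1}\End(u|_J)$ has components $O(\ell^{5/3})$ in $\f_1$ and $O(\ell^{8/3})$ in $\f_2$. So this element equals $\End(w_1)$ for a control $w_1$ with $\|w_1\|_{L^1}\le C\ell^{4/3}$. Let $w$ be $\pi w_0$ followed by $w_1$. Then
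\begin{equation}\label{eq:w}
\End(w)=\End(u|_J),\qquad\|w\|_{L^1}\le\|\End(u|_J)\|+C\ell^{4/3}.
\end{equation}

Let $v$ be $w$ followed by the reversed control $t\mapsto-u(b-t)$, $t\in[0,\ell]$, and write $\xi_j:=\xi_j(v)$. By construction,
\[
\xi_1=\xi_2=0,\qquad\|v\|_{L^1}\le C\ell,\qquad\int\rho(v)\,dt\le C\ell^{4/3}.
\]
The map $\Theta$ in~\eqref{eq:Theta} is the flow of $v$ conjugated by $\Phi^a$. As $|\xi_j|\le C\ell^j$, the Chen--Strichartz formula gives
\[
\|\Theta-\id\|_{C^1(B)}\le\e:=C\ell^3,\qquad\Theta(0)=Z_a(\xi_3+\xi_4+\xi_5)+O(\ell^6).
\]

Let $j\in\{3,4,5\}$. For $i<j$ we have $Z_a(\xi_i)\in V_{j-1}$, and for $i>j$ we have $Z_a(\xi_i)=O(\ell^{j+1})$. Each bracket in~\eqref{eq:log} has the form $[v(s),\zeta]$ with $\zeta\in\f_{j-1}$, so
\[
\dist(Z_a(\xi_j),V_{j-1})\le C\|v\|_{L^1}^{j-1}\int\rho(v)\,dt\le C\ell^{j+1/3}.
\]
Therefore $\dist(\Theta(0),V_{j-1})+\e^2\le C\ell^{j+1/3}$. The same bound holds for $j=1,2$, because $|\Theta(0)|\le C\ell^3$. Lemma~\ref{lem:correction} with $K=5$ yields $\ell-\|w\|_{L^1}\le C\ell^{16/15}$, and we conclude by~\eqref{eq:w}.
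\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}.ii]
Let $J$ be a short interval of length $\ell$. Choose an interval $J'$ of length $L:=\ell^{30/31}$ with $J\subset J'\subset[0,T]$, and set $q:=\End(u|_{J'})$. By Lemma~\ref{lem:almost}, we have $L/2\le L-CL^{16/15}\le\|q\|\le L$.

Let $u'$ be obtained from $u|_{J'}$ by replacing $u$ with $\bar u_J$ on $J$. The end-points in $\FF$ of the two controls on $J$ have the same first component. Hence $\End(u')=q\exp(z)$, with $z\in\f_2$ and $|z|\le C\ell^2\le c_0L^2$. By~\eqref{eq:Lip} and~\eqref{eq:gain},
\[
L-CL^{16/15}\le\|q\|\le\|u'\|_{L^1}+C\frac{\ell^2}{L}\le L-\tfrac12\ell\,\theta(J)^2+C\frac{\ell^2}{L}.
\]
Since $L^{16/15}=\ell^2/L=\ell^{32/31}$, we get $\theta(J)\le C\ell^{1/62}$. Proposition~\ref{prop:Camp} completes the proof.
\end{proof}

\subsection{Two consequences and an example}

A curve satisfying the Goh conditions of order 5 is contained in the set where $\D^5\ne TM$. So Theorem~\ref{thm:criterion}.ii has the following consequence.

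\begin{corollary}
A geodesic that passes through one point $p$ with $\D^5_p=T_pM$ is of class $C^{1,1/62}$ on its whole domain, whatever the step at its other points.
\end{corollary}

In the analytic category, the condition on jets can be replaced by a condition on curves.

\begin{corollary}
Let $(M,\D,g)$ be an analytic sub-Riemannian manifold of rank $2$ in which no nonconstant horizontal curve satisfies the Goh conditions of order $3$. Then every geodesic is of class $C^{1,1/5}$ and is analytic outside a closed countable set.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:criterion}.i, Proposition~\ref{prop:PMP}, and Lemma~\ref{lem:smooth}, it suffices to show that the set $S$ of an abnormal lift $\mu$ of a geodesic is countable. If not, one of the sets $E=\{\nu=k\}$ with $k\ge4$ is uncountable. Each $E\setminus E^{(m)}$ is countable, so some $t_0$ belongs to all the sets $E^{(m)}$. Define $R$ using an analytic frame. The proof of~\eqref{eq:derived} shows that the functions $h_I$ with $|I|\le3$ vanish to infinite order at $\mu(t_0)$ along the integral curve of $R$. By analyticity, they vanish on it identically. Its projection to $M$ is a nonconstant horizontal curve satisfying the Goh conditions of order 3, a contradiction.
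\end{proof}

We close with an example showing that the conclusion of Theorem~\ref{thm:criterion}.i cannot be improved to $C^2$. On $\R^4$, with coordinates $(x,y,z,w)$, let $P:=z-\frac25xy$, and declare the vector fields
\[
X=\partial_x,\qquad Y=\partial_y+x\partial_z+P^2\partial_w
\]
orthonormal. By~\cite[Theorem A]{CLN26}, the curve $t\mapsto(t\sqrt{|t|},\,t,\,\frac25|t|^{5/2},\,0)$ minimizes length for $|t|\le10^{-8}$, and its arc-length parametrization is not $C^{1,\alpha}$ for any $\alpha>\frac12$. Since
\[
[X,Y]=\partial_z-\tfrac45yP\,\partial_w,\qquad[X,[X,Y]]=\tfrac8{25}y^2\,\partial_w ,
\]
we have $\D^3=T\R^4$ wherever $y\ne0$. So this geodesic does not satisfy the Goh conditions of order 3, and the best exponent in Theorem~\ref{thm:criterion}.i lies between $\frac15$ and $\frac12$.

The same paper announces rank-2 Carnot groups with geodesics whose velocity has arbitrarily small optimal H\"older exponent~\cite[Theorem B]{CLN26}. In view of that result, some hypothesis on the distribution or on the curve is needed for any statement with a uniform exponent, such as Theorems~\ref{thm:main} and~\ref{thm:criterion}.

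\end{document}
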